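# Euclidean algorithms are Gaussian for every modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cost of the binary Euclidean algorithm on (u, q) is asymptotically normal when the odd modulus q is fixed and only u is random. We also prove the corresponding theorem for the classical algorithm, and the Cauchy law for Dedekind sums with a fixed denominator. The main new ingredient is a coalescence theorem for runs of the binary algorithm.

## 1. Introduction

A step of the binary algorithm replaces the larger of two odd numbers by the odd part of their difference, which requires a division by some $2^k$. It then exchanges the two numbers if necessary. Following Morris [Mo], a *regular cost* is a function $c:\{1,2\}\times\mathbb N\to[0,\infty)$, not identically zero, with $c(i,k)\ll k$. A step costs $c(1,k)$ if it ends with an exchange, and $c(2,k)$ otherwise. Let $C(u,q)$ be the total cost of processing the odd parts of $u$ and $q$. Examples are the numbers of subtractions, halvings and exchanges.

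### Previous results

For the binary algorithm, Brent [Br] conjectured the mean number of steps over $u<q\le N$. Vallée [Val] proved that it is asymptotic to a multiple of $\log N$. Morris [Mo] proved Brent's formula and showed that every regular cost has mean $\sim\mu(c)\log N$, with $\mu(c)$ explicit. To my knowledge no limit law was known, and for fixed $q$ not even the mean was known.

For the classical algorithm, the mean for fixed $q$ is due to Heilbronn [Hei] and Porter [Po], and Bykovskii [By] bounded the variance. The Gaussian laws of Hensley [Hen] and Baladi–Vallée [BV] average over $q$, as does Vardi's Cauchy law for Dedekind sums [Var]. Aistleitner, Borda and Hauke [ABH] prove concentration and tail bounds for fixed $q$, and record both fixed-denominator limit laws as open.

### New results

**Theorem 1.** *For every regular cost $c$ there is $\sigma(c)>0$ with the following property. Let $q\to\infty$ through odd integers, and let $u$ be uniform in $\{1,\dots,q-1\}$. Then*
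$$\frac{C(u,q)-\mu(c)\log q}{\sigma(c)\sqrt{\log q}}\Rightarrow\mathcal N(0,1),\qquad \mathbb E\,C(u,q)\sim\mu(c)\log q .$$
*The same holds if $u$ is required to be odd, or coprime to $q$, or both.*

Averaging over $q$ gives the central limit theorem for odd pairs $u<q\le N$.

**Theorem 2.** *Let $q\to\infty$ through all integers. Let $a$ be uniform among the units modulo $q$, and write $a/q=[0;a_1,\dots,a_n]$ with $a_n\ge2$.*

*(a) Let $b:\mathbb N\to[0,\infty)$ be not identically zero, with $b(m)\ll\log 2m$. Then*
$$\frac{\sum_i b(a_i)-\mu_b\log q}{\sigma_b\sqrt{\log q}}\Rightarrow\mathcal N(0,1),$$
*where $\mu_b,\sigma_b>0$ are the Baladi–Vallée constants. In particular, the number of division steps is asymptotically normal.*

*(b) The normalised Dedekind sum $2\pi s(a,q)/\log q$ converges to the standard Cauchy law.*

### Method and external inputs

The first half of the continued fraction of $a/q$ is governed by the approximate position of $a$. The second half is governed by that of its inverse $\bar a$ modulo $q$. Expansion in $\mathrm{SL}_2(\mathbb Z/q)$ makes these positions independent. This idea comes from work on Zaremba's conjecture [MMS, Sh, Z].

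The binary algorithm has no such symmetry. We show instead that binary runs started at nearby points of one classical run merge (§6). This allows us to replace the true second half of a run by one that is governed by a modular inverse.

Besides standard facts and the averaged theorems of [Mo, BV, Var], we use one external result, Theorem Z below. For squarefree moduli it is due to Bourgain, Gamburd and Sarnak [BGS]. The general case is from Zhang's preprint [Z].

**Notation.** Throughout,
$$L=\log q,\qquad h=L^{1/10},\qquad Q=\lfloor (qe^{-h})^{1/2}\rfloor .$$
A *pair* is a vector $w=(w_1,w_2)$ of positive integers, and $|w|=\max w_i$. It is *primitive* if its entries are coprime. "Whp" means with probability tending to 1. We use the bounds $q/\varphi(q)\ll\log L$ and $\sum_{d\mid q}1/d\ll\log L$.

## 2. Inversion decorrelates slowly varying functions

**Theorem Z** ($\ell^2$-flattening, [Z, §2]). *Given $\gamma,\kappa_0>0$, there are $\varepsilon,\eta>0$ such that the following holds for large $d$. Let $\nu$ be a probability measure on $\mathrm{SL}_2(\mathbb Z/d)$ with $\|\nu\|_2>d^{-3/2+\gamma}$. Suppose that*
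$$\nu\{x:\operatorname{Tr}(bx)\equiv t \bmod d_1\}<d_1^{-\kappa_0}\tag{1}$$
*for all $t$, all $d_1\mid d$ with $d_1>d^\varepsilon$, and all matrices $b$ that are nonzero modulo every prime factor of $d$. Then $\|\nu*\nu\|_2<d^{-\eta}\|\nu\|_2$.*

The matrices $U=\begin{pmatrix}1&2\\0&1\end{pmatrix}$ and $V=U^{\mathsf T}$ freely generate a free group $\Lambda$. Let $\Pi_U$ and $\Pi_V$ be the averages of $U^k$ and $V^k$ over $|k|\le N$. The *level* of an irreducible representation of $\mathrm{SL}_2(\mathbb Z/q)$ is the least $d\mid q$ such that it factors through $\mathrm{SL}_2(\mathbb Z/d)$. The next lemma follows the Bourgain–Gamburd method [BG].

**Lemma 3.** *There are absolute $A\ge1$ and $\kappa_1>0$ such that, for large $N$, we have $\|\Pi_U\Pi_V\|\le N^{-\kappa_1}$ in every irreducible unitary representation of level $d>N^A$.*

*Proof.* Let $\nu$ be the symmetric probability measure $\Pi_U\Pi_V^2\Pi_U$ on $\Lambda$.

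*Atoms.* Let $Y$ be the set of reduced words beginning with $U^{\pm1}$. The sets $V^kY$ are pairwise disjoint, and so are the sets $U^kY^c$. Hence on $\ell^2(\Lambda)$,
$$\|\Pi_U\Pi_V\|\le\|\Pi_U1_{Y^c}\|+\|1_Y\Pi_V\|\le2(2N+1)^{-1/2}.$$
So the atoms of $\nu^{*j}$ have mass at most $(2/N)^j$. Its support consists of words of length at most $4Nj$, and a coset of a cyclic subgroup contains $O(Nj)$ such words. For $j\ge3$, such a coset therefore has mass at most $N^{-j/2}$.

*Affine subspaces.* Let $\alpha_k(j)$ be the supremum of $\nu^{*j}(W)$ over affine subspaces $W\subset M_2(\mathbb R)$ of dimension at most $k\le3$, and put $\alpha_{-1}=0$. If $W$ meets $\Lambda$, its stabiliser under left multiplication is a proper algebraic subgroup of $\mathrm{SL}_2$. It is thus virtually solvable, and meets $\Lambda$ in a cyclic group. For independent $x,x'\sim\nu^{*j}$ and $y\sim\nu^{*i}$, Cauchy–Schwarz gives
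$$\nu^{*(i+j)}(W)^2\le\mathbb P(y\in x^{-1}W\cap x'^{-1}W)\le N^{-j/2}+\alpha_{k-1}(i).$$
By induction on $k$, $\alpha_3(4j)\le2N^{-j/32}$.

*Congruences.* Let $d_1\ge N^{102}$ and $j=\lfloor\log d_1/(17\log N)\rfloor$. Matrices in the support of $\nu^{*i}$ have entries at most $N^{4i}$. Consider those in the support of $\nu^{*j}$ that satisfy the congruence in (1). The determinant of any four of their differences is divisible by $d_1$ and smaller than $N^{17j}\le d_1$ in absolute value, so it vanishes. These matrices therefore lie in an affine hyperplane, and have mass at most $2N^{-\lfloor j/4\rfloor/32}$ once $j\ge12$.

This proves (1) for $\nu^{*j}$, with an absolute $\kappa_0$, whenever $d_1\ge N^{204}$. The bound persists under further convolution.

*Flattening.* Take $\gamma=1/4$, $A=\max(1,204/\varepsilon)$ and $J=\lceil\log d/\log N\rceil$. Boundedly many applications of Theorem Z, starting from $\nu^{*J}$, give $\|\nu^{*MJ}\|_2\le d^{-5/4}$ modulo $d$, with $M$ absolute.

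A representation of level $d$ has dimension $\gg d^{3/4}$. Indeed, the standard unipotent has an eigenvalue of order $d$, and diagonal conjugation raises this eigenvalue to any unit square power. Taking the trace of $\nu^{*2MJ}$ in the regular representation, every eigenvalue $z$ of $\nu$ at level $d$ satisfies
$$d^{3/4}z^{2MJ}\ll d^{3}d^{-5/2}.$$
Since the largest such $z$ is $\|\Pi_U\Pi_V\|^2$, the lemma follows. ∎

For $F:\mathbb Z/q\to\mathbb C$, write $\langle F\rangle$ for its mean and $\operatorname{TV}(F)=\sum_a|F(a+1)-F(a)|$.

**Proposition 4.** *There is an absolute $\kappa>0$ such that, if $|F|,|G|\le1$ and $\operatorname{TV}(F),\operatorname{TV}(G)\le q/H$, then*
$$\sum_{(a,q)=1}F(a)G(\bar a)=\varphi(q)\langle F\rangle\langle G\rangle+O(qH^{-\kappa}).$$

*Proof.* By subtracting means and using symmetry, we may assume $\langle F\rangle=0$. We may also assume that $H$ is large. Put $N=\lfloor H^{1/(3A)}\rfloor$.

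Extend $F$ and $G$ by zero to $\mathbb P^1(\mathbb Z/q)$, and let $\iota x=-1/x$. After reflecting $G$, the sum is the bilinear pairing $(F,\iota G)$. It equals $(\Pi_UF,\iota\Pi_UG)+O(qN/H)$. Since $\iota\Pi_U=\Pi_V\iota$, Lemma 3 bounds the contribution of levels above $N^A$ by $O(qN^{-\kappa_1})$.

The component of level $d$ consists of functions constant on the fibres of $\mathbb P^1(\mathbb Z/q)\to\mathbb P^1(\mathbb Z/d)$. Each fibre has at least $q/d$ points. The function $F$ is supported on $d$ fibres, and its sum over each is at most $\operatorname{TV}(F)$ in absolute value, because $\langle F\rangle=0$. Its projection therefore has squared norm at most $qd^2/H^2$. So the levels up to $N^A$ contribute $O(qN^{3A/2}/H)$. ∎

For prime $q$, Proposition 4 also follows directly from [MMS, Lemma 4], without Theorem Z.

## 3. Sites and the Farey law

Let $\Phi$ subtract the smaller entry of a primitive pair from the larger, and let it fix $(1,1)$. The pairs $\Phi^jw$, $j\ge0$, are the *descendants* of $w$.

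For primitive $r$, let $J_r=(s_1/r_1,s_2/r_2)\subset[0,1]$ be the Farey interval with $s_2r_1-s_1r_2=1$. Its length is $1/(r_1r_2)$. The pairs $w$ with $r\cdot w=q$ are
$$w=(s_2q-r_2a,\ r_1a-s_1q),\qquad a\in\mathbb Z,\quad a/q\in J_r,$$
and $w$ is primitive exactly when $(a,q)=1$. The *residue* $a$ is characterised by
$$w\equiv a\,(-r_2,r_1)\pmod q.\tag{2}$$

A *site* is a solution of $r\cdot w=q$ in primitive pairs, as in [Hei]. We call $r$ its *row*. The sites of residue $a$ correspond to the nested Farey intervals containing $a/q$. They form a *chain*, which starts at $r=(1,1)$, $w=(q-a,a)$ and proceeds by
$$(r_1,r_2;\,w_1,w_2)\mapsto(r_1,r_1+r_2;\,w_1-w_2,w_2)\tag{3}$$
or its mirror image. By (2), interchanging the two coordinates replaces $a$ by $-a$. Interchanging $r$ and $w$ replaces $a$ by $-\bar a$.

Let $\mathcal F_N$ be the set of primitive $w$ with $|w|\le N<w_1+w_2$. The intervals $J_w$, $w\in\mathcal F_N$, form the Farey dissection of order $N$. So the weights $1/(w_1w_2)$ define a probability measure on $\mathcal F_N$, the *Farey law*.

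The chain of $a$ has exactly one row $r^*(a)\in\mathcal F_Q$ and exactly one second component $w^*(a)\in\mathcal F_Q$. They are determined, modulo 1, by
$$a/q\in J_{r^*(a)},\qquad -\bar a/q\in J_{w^*(a)}.\tag{4}$$

Call a unit $a$ *balanced* if every site in its chain has $r_1/r_2,\ w_1/w_2\in[L^{-3},L^3]$.

**Lemma 5.** *Let $Y\ge1$ and $x,Z>0$. The number of units whose chain contains a site with $r_iw_j\le q/Z$ and $r_i\in[x,xe^Y]$, for some $i\ne j$, is $O(qY\log L/Z)$. In particular, only $O(qL^{-2}\log L)$ units are unbalanced.*

*Proof.* By (2), $w_j\equiv\pm ar_i$. So $r_i=dm$ and $w_j=dm'$ with $d=(r_i,q)$, and each choice of $r_i,w_j$ allows $O(d)$ values of $a$. The count is therefore
$$\ll\sum_{d\mid q}d\sum_{dm\in[x,xe^Y]}\frac{q}{Zd^2m}\ll \frac{qY\log L}{Z}.$$
If $r_j\ge Zr_i$ or $w_i\ge Zw_j$, then $r_iw_j\le q/Z$. Taking $Y=L$ and $Z=L^3$ gives the last claim. ∎

**Lemma 6.** *Let $f_N$ be functions on primitive pairs with $|f_N|\le1$. Suppose that, for each fixed $t>0$, their average over $w_1+w_2\le tN$ tends to $z$, and that the average of $|f_N\circ\Phi-f_N|$ over this set tends to $0$. Then the Farey average of $f_N$ on $\mathcal F_N$ tends to $z$.*

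*Proof.* Let $\triangle=\{x\in\mathbb R_+^2:x_1+x_2\le1\}$. Iterating the second hypothesis shows that the average over $tNE\triangle$ tends to $z$, for each fixed nonnegative $E\in\mathrm{SL}_2(\mathbb Z)$.

Almost every direction has unbounded partial quotients. It therefore lies in arbitrarily thin cones $E\mathbb R_+^2$ for which the ratio of the column sums of $E$ is arbitrarily near 1: stop one subtraction after a long run. These cones are nested or disjoint. Hence each sector $\{x\in t\triangle:x_1/x_2\in I\}$ can be approximated in measure by finite disjoint unions of triangles $t'E\triangle$. So the average over its $N$-fold dilate tends to $z$.

Differences of sectors give cells of arbitrarily small diameter. The conclusion thus extends to averages with any compactly supported Riemann integrable weight. Apply this to $1/(x_1x_2)$ on $\{x_1,x_2\le1<x_1+x_2\}$, truncated near the axes. The integral of this weight is $\pi^2/6$, and primitive pairs have density $6/\pi^2$. So the truncation loses arbitrarily little Farey mass. ∎

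The same truncation shows that a property which fails for only $o(N^2)$ primitive pairs with $|w|\le N$ holds whp under the Farey law.

## 4. Proof of Theorem 2

The *word* of $w$ records which entry, 1 or 2, is reduced by each application of $\Phi$ until $(1,1)$ is reached. The run lengths in the word of $(q-a,a)$ are the partial quotients $a_i$, up to a change of 1 at each end.

For (a), let $B(w)$ be the sum of $b$ over the run lengths. For balanced $a$ we have $\sum b(a_i)=B(q-a,a)+O(\log L)$.

For (b), let $B(w)$ be the number of 1s minus the number of 2s. The formula $12s(a,q)=\sum(-1)^{i+1}a_i+O(1)$ (see [Hi]) gives $12s(a,q)=B(q-a,a)+O(1)$.

The theorems of [BV] and [Var] are statements (a) and (b) for a uniform reduced fraction of denominator at most $N$, with $\log N$ in place of $\log q$. One application of $\Phi$ changes $B$ by an amount that is bounded in probability. Applying Lemma 6 to characteristic functions, we find that $B$ has the same limit laws under the Farey law.

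By (4), a function of $r^*(a)$ bounded by 1 has the form $F(a)$ with $\operatorname{TV}(F)\ll Q^2\le qe^{-h}$. Its mean is its Farey average plus $O(e^{-h})$. The same holds for functions of $w^*(a)$, viewed as functions of $\bar a$. By Proposition 4, $r^*$ and $w^*$ are asymptotically independent with the Farey law, uniformly over products of bounded test functions.

Let $a$ be balanced. By (3), the word of $(q-a,a)$ consists of three parts:

1. the word of $r^*$, reversed and with the letters interchanged;
2. a middle part;
3. the word of $w^*$.

In the middle part the entries of the row stay in $[Qe^{-h},Qe^{2h}]$. Rows grow exponentially with the number of runs, so this part has $O(h)$ runs. By Lemma 5 with $Y=3h$ and $Z=L^{1/2}$, whp they all have length at most $L^{1/2}$. Thus whp
$$B(q-a,a)=\begin{cases}B(r^*)+B(w^*)+O(h\log L)&\text{in (a)},\\-B(r^*)+B(w^*)+O(hL^{1/2})&\text{in (b)}.\end{cases}$$
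The errors are $o(\sqrt L)$ and $o(L)$ respectively, and $2\log Q=L+O(h)$. Adding two independent Gaussian variables, or two independent Cauchy variables, proves the theorem. ∎

## 5. A Markov model for the binary algorithm

We divide the binary algorithm into *ticks* $T$, each containing one halving. The state is a pair $w$ with $w_2$ odd. We carry a row $r$ along so that $r\cdot w$ stays constant. Put
$$\rho=r_1/r_2,\qquad p=\frac{\rho}{1+\rho},\qquad\tilde p=1-p,\qquad\ell=\log(r_1r_2).$$

| type | condition | new $w$ | new $r$ | new $\rho$ | probability |
|---|---|---|---|---|---|
| 0 | $w_1$ even | $(w_1/2,\,w_2)$ | $(2r_1,\,r_2)$ | $2\rho$ | $1/2$ |
| 1 | $w_1$ odd, $w_1<w_2$ | $((w_2-w_1)/2,\,w_1)$ | $(2r_2,\,r_1+r_2)$ | $2\tilde p$ | $p/2$ |
| 2 | $w_1$ odd, $w_1>w_2$ | $((w_1-w_2)/2,\,w_2)$ | $(2r_1,\,r_1+r_2)$ | $2p$ | $\tilde p/2$ |

A step is a subtraction tick (type 1 or 2) followed by $k-1$ ticks of type 0. It costs $c(i,k)$, where $i$ is the type of the next tick, if there is one. Each tick at least halves $w_1w_2$, so $C(w)\ll\log(w_1w_2)$. Each tick at least doubles $r_1r_2$ and at most doubles $|r|$.

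The *model* is the Markov chain on rows with the probabilities in the last column. In it, a string of types leading from $r$ to $r'$ has probability $r_1r_2/(r_1'r_2')$.

Let $\Delta(r,N)$ be the set of primitive $w$ with $w_2$ odd and $r\cdot w\le N$. Its elements that begin with a given string correspond bijectively to $\Delta(r',N)$. Möbius inversion gives
$$\#\Delta(r,N)=\frac{2N^2}{\pi^2r_1r_2}\Big(1+O\Big(\frac{|r|\log N}N\Big)\Big).\tag{5}$$
So the model describes a uniform element of $\Delta(r,N)$ as long as the row is $o(N/\log N)$.

Define
$$\mathsf Df(\rho)=f(2\rho),\qquad\mathsf Sf(\rho)=\tilde pf(p)+pf(\tilde p),\qquad\mathsf R=\sum_{k\ge1}2^{-k}\mathsf D^k.$$
The *tick chain* $\rho_n$ has transition operator $\mathsf P=(\mathsf D+\mathsf{SD})/2$. The *step chain* $s_n\in(0,1]$ records $\rho/2$ just after each subtraction tick, and has transition operator $\mathsf{RS}$.

Put $\partial=\rho\,d/d\rho$ and $\omega(\rho)=\rho^{1/2}+\rho^{-1/2}$. Let $\mathcal L$ be the space of $C^1$ functions on $(0,\infty)$ with $|\partial f|\ll\omega$.

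**Lemma 7.** *Let $\mathsf Q$ be $\mathsf P$ or $\mathsf{RS}$. Then $\mathsf Q^n\omega\ll\omega$ uniformly in $n$. There are a stationary law $\pi$ and a constant $\vartheta<1$ such that, for $f\in\mathcal L$ bounded on the state space,*
$$|\mathsf Q^nf-\pi(f)|\ll_f\min(1,\vartheta^n\omega).$$
*Moreover $g_f=\sum_{n\ge0}(\mathsf Q^nf-\pi(f))$ belongs to $\mathcal L$, solves $g_f-\mathsf Qg_f=f-\pi(f)$, and satisfies $|g_f|\ll1+|\log\rho|$ on the state space.*

*Proof.* We have $\mathsf R\omega=\alpha\rho^{1/2}+\beta\rho^{-1/2}$, where $\alpha=1/(\sqrt2-1)$ and $\beta=1/(2\sqrt2-1)$. We claim that
$$|\partial f|\le\mathsf R\omega\quad\Longrightarrow\quad|\partial\mathsf Sf|\le0.96\,\omega.\tag{6}$$
Differentiation gives
$$\partial\mathsf Sf=\tilde p^2(\partial f)(p)-p^2(\partial f)(\tilde p)+p\tilde p\,(f(\tilde p)-f(p)).$$
With $t=\sqrt{p\tilde p}=1/\omega\le1/2$, it follows that
$$\frac{|\partial\mathsf Sf|}\omega\le\alpha t^2(p^{3/2}+\tilde p^{3/2})+\beta(p^{5/2}+\tilde p^{5/2})+(2\alpha t^3+2\beta t^2)\sqrt{1-2t}.$$
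Now $p^{3/2}+\tilde p^{3/2}\le\sqrt{1-2t^2}\le1-t^2$ and $p^{5/2}+\tilde p^{5/2}\le1-2t^2$. The first two terms therefore total at most $\beta+(\alpha-2\beta)^2/(4\alpha)<0.728$. The remaining two are maximal at $t=3/7$ and $t=2/5$, and are less than $0.144$ and $0.079$. This proves (6).

Thus $\mathsf{RS}$ contracts the seminorm $\sup|\partial f|/\mathsf R\omega$. For $\mathsf P$ use the weight $\hat\omega=\mathsf D^{-1}\mathsf R\omega=(\omega+\mathsf R\omega)/2$. By (6), $|\partial f|\le\hat\omega$ implies $|\partial\mathsf Pf|\le\hat\omega-0.02\,\omega$.

All these weights are comparable. Hence, for every $f\in\mathcal L$, both $|\partial\mathsf Q^nf|$ and $|\mathsf Q^{n+1}f-\mathsf Q^nf|$ are $O(\vartheta^n\omega)$. Taking $f=\omega$ gives the moment bound and tightness. The other assertions follow by summation. ∎

For either chain, with a fixed initial state, ergodic averages of continuous functions of size $O(1+\log^2\rho)$ converge in probability. For bounded $f\in\mathcal L$ this follows from the decay of correlations. The general case follows by approximation, using the moment bound. The moment bound also gives $\max_{j\le n}|\log\rho_j|\ll\log n$ whp.

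**Proposition 8.** *There are $\mu,\sigma>0$ with the following property. Start the model at any fixed row, and let $K$ be the first tick with $\ell_K\ge2t$. Let $X$ be the cost of the steps completed by then. As $t\to\infty$,*
$$(X-\mu t)/\sqrt t\Rightarrow\mathcal N(0,\sigma^2),$$
*and whp $\ell_K-2t$ and $|\log\rho_K|$ are $O(\log t)$.*

*Proof.* A transition of the step chain from $s_j$, with data $(i,k)$, costs $c_j=c(i,k)$ and increases $\log r_2$ by $y_j=\log(1+2^ks_j)$. The conditional means of $c_j$ and $y_j$ lie in $\mathcal L$ and are bounded on $(0,1]$. Let $\bar c,\bar y>0$ be their stationary means, and put $\mu=\bar c/\bar y$. Lemma 7 supplies a function $g$ such that
$$Z_j=c_j-\mu y_j+g(s_{j+1})-g(s_j)$$
are martingale differences. They have bounded fourth moments, and their averaged conditional variances converge to a constant, which we write as $\sigma^2\bar y$.

Since $K\le3t+1$ and $\ell=2\log r_2+\log\rho$, the last assertions hold. Whp $\log r_2=t+O(\log t)$ at time $K$, so the number of steps is $\sim t/\bar y$ in probability. Apply the martingale central limit theorem, and use Doob's inequality to replace the deterministic time by the random one. This gives the stated convergence.

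Suppose that $\sigma=0$. Then $Z_j=0$ for every transition from the support of $\pi$. This support is closed and invariant under all transitions, so it contains the attracting fixed point of each cycle of transitions. Summing around a cycle shows that its cost is $\mu$ times the logarithm of its leading eigenvalue.

The transitions $(i,k)=(2,2)$ and $(1,1)$ act on $(s,1)^{\mathsf T}$ by
$$\begin{pmatrix}4&0\\4&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&1\\2&1\end{pmatrix},$$
with leading eigenvalues 4 and 2. Costs add, so the product would have leading eigenvalue 8. Its leading eigenvalue is $(5+\sqrt{57})/2$, a contradiction. ∎

**Corollary 9.** *For $w$ uniform among primitive pairs with $w_1+w_2\le N$, we have $(C(w)-\mu\log N)/\sqrt{\log N}\Rightarrow\mathcal N(0,\sigma^2)$.*

*Proof.* First let $w$ be uniform in $\Delta(r,N)$, with $r$ fixed. Apply (5) and Proposition 8 with $t=\log N-(\log N)^{1/4}$. At time $K$ the pair has product at most $N^2e^{-2t}$, so whp the remaining cost is $O((\log N)^{1/4})$. Taking $r=(1,1)$ covers the pairs with $w_2$ odd. After a swap and one halving, the other pairs form $\Delta((2,1),N)$. ∎

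From now on $\pi$ is the stationary law of the tick chain. Put $\eta(\rho)=-p\log p-\tilde p\log\tilde p$. The conditional mean increment of $\ell$ is $\log2+\eta/2$. Set
$$\delta_0=\pi(\eta)/2>0,\qquad\lambda=\log2+\delta_0,\qquad g=g_{\eta/2}.$$
Then
$$M_n=\ell_n-\lambda n+g(\rho_n)\tag{7}$$
is a martingale whose increments have $L^2$ norm $O(1+|\log\rho_0|)$.

## 6. Coalescence

This section proves that a moderate number of classical subtractions hardly changes the binary cost.

**Proposition 10.** *For all but $o(N^2)$ primitive pairs $w$ with $|w|\le N$, every descendant $z$ of $w$ with $\min z_i\ge N\exp(-(\log N)^{1/9})$ satisfies*
$$|C(z)-C(w)|\ll(\log N)^{1/3}.$$

The proof has two parts. Two runs cannot cross, which bounds the mean of their separation. On the other hand, their separation fluctuates until they merge.

### 6.1. Monotonicity

On unordered primitive pairs, $T$ subtracts if both entries are odd, and then halves the even entry. Let $T$ fix $(1,1)$. The following computation is related to Raney's transducers [Ra].

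**Lemma 11.** *Up to the order of the entries, $T\Phi w\in\{Tw,\Phi Tw,\Phi^2Tw\}$. Hence if $z$ is a descendant of $w$, then $Tz$ is a descendant of $Tw$.*

*Proof.* If both entries are odd, then $T\Phi w=Tw$. Otherwise write $w=(2x,y)$ with $y$ odd, so that $Tw=(x,y)$.

- If $2x<y$, then $T\Phi w=(x,y-2x)=\Phi^2Tw$.
- If $x<y<2x$, then $T\Phi w=(2x-y,y-x)=\Phi^2Tw$.
- If $y<x$, then $T\Phi w=(x-y,y)=\Phi Tw$.

The case $x=y=1$ is trivial. ∎

Apart from the terminal cases, these are identities between linear maps.

### 6.2. The effect of one parity bit

Let $\xi_n=-1$ if tick $n$ has type 0, and $\xi_n=1$ otherwise. Put $\psi=\delta_0+g-\mathsf Dg$. A tick of type 0 has probability $1/2$ and changes $M_n$ by $-\psi(\rho_n)$. Since $M_n$ is a martingale,
$$\mathbb E[(M_{n+1}-M_n)\xi_n\mid\text{past}]=\psi(\rho_n).\tag{8}$$

**Lemma 12.** *The function $\psi$ is bounded. There is a compactly supported $C^1$ function $f_0$ with $\pi(f_0)>0$ and*
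$$0\le f_0(\rho)\le\tfrac12p\tilde p\,\big(|\psi(2p)|-|\psi(2\tilde p)|\big)^2 .$$

*Proof.* The equation $g-\mathsf Pg=\eta/2-\delta_0$ gives
$$2\psi=\eta+\mathsf{SD}g-\mathsf Dg,\qquad\Gamma:=2g-\mathsf Dg=\mathsf{SD}g+\eta-2\delta_0.\tag{9}$$

*Boundedness.* The first identity and the bounds in Lemma 7 give $\psi(\rho)=O(\rho^{1/2})$ as $\rho\to0$. So $\Gamma-\mathsf D\Gamma$ is bounded on $(0,1]$. The second identity shows that $\Gamma(\rho)=\Gamma(1/\rho)$, so $\Gamma-\mathsf D\Gamma$ is bounded everywhere. Since $g=\sum_{j\ge0}2^{-j-1}\mathsf D^j\Gamma$, the function $\psi$ is bounded.

*Asymmetry.* Suppose that $|\psi(2p)|=|\psi(2\tilde p)|$ for all $p$. Then $\psi(2)=0$, and since $\psi$ is $C^1$ at 2, we get $\psi(\rho)=O(\rho)$ as $\rho\to0$. Put $\gamma_m=g(2/m)$. At $\rho=1/m$, the first identity in (9) yields
$$\frac{\gamma_m}m-\frac{\gamma_{m+1}}{m+1}=\frac{\log m+O(1)}{m^2}.$$
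Summing to infinity gives $\gamma_m=\log m+O(1)$. But $\gamma_{2m}-\gamma_m=\psi(1/m)-\delta_0\to-\delta_0<0$, a contradiction.

*Support.* It remains to show that $\pi$ has full support. Its support is invariant under doubling and under $\phi(\rho)=2/(1+\rho)$. In the coordinate $\log\rho$, doubling is an isometry and $\phi$ strictly decreases distances. Every $\rho\in[1/2,1]$ equals $\phi(2^j\rho')$ for some $j\ge0$ and $\rho'\in[1/2,1]$. So the maximal distance from a point of $[1/2,1]$ to the support is zero. Doubling and $\phi$ then give all of $(0,\infty)$. ∎

### 6.3. Proof of Proposition 10

By symmetry, and after replacing $N$ by $3N$, it suffices to treat $w$ uniform in $\Delta((2,1),N)$. Let $n\ge d\ge2$ be parameters.

**The coupling.** Apply the moves (3) to $w$ and the row $r=(2,1)$ until the row has an even entry and its largest entry exceeds $e^d$. Then put the even entry first. This gives
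$$w=E_0w',\qquad r'=rE_0,\qquad |r'|\le4e^d,$$
where $E_0$ is a nonnegative unimodular matrix. Given $E_0$, the pair $w'$ is uniform in $\Delta(r',N)$.

Now apply ticks to both pairs, marking the second run with primes. By Lemma 11, after $j$ ticks the pairs and rows are related in the same way by a nonnegative unimodular matrix $E_j$. In particular
$$\ell_j'\ge\ell_j.\tag{10}$$

Both rows always have parity (even, odd). This has two consequences.

- Modulo 2, $E_j$ permutes the classes $(0,1)$ and $(1,1)$. Thus $\xi_j'=\epsilon_j\xi_j$, where the sign $\epsilon_j$ is determined by $E_j$.
- If $E_j\ne I$, then $E_j$ is not a permutation matrix, so one of its rows dominates the other entrywise. Then $E_j$ determines which entry of $T^jw$ is larger. So $E_j$ and $\xi_j'$ determine the type of the unprimed tick.

Let $\tau$ be the first $j$ with $E_j=I$. From time $\tau$ on, the runs agree. Let $\mathcal G_j$ be generated by $E_0$ and the first $j$ primed types. Both runs are adapted to this filtration.

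Letting $N\to\infty$ in (5), with $d$ fixed, defines a coupling of two copies of the model. The primed copy is Markov with respect to $\mathcal G_j$. The unprimed copy is Markov with respect to its own filtration. We claim that in this coupling
$$\mathbb P(\tau>n)\ll d\sqrt{(\log n)/n}.\tag{11}$$

**An upper bound for the fluctuations.** Put $W_n=\sum_{j<n}\psi(\rho_j)\xi_j$. This is a martingale with bounded increments in both filtrations. Applying (8) in each of them gives
$$\mathbb E[M_nW_n]=\sum_{j<n}\mathbb E\,\psi(\rho_j)^2,\qquad\mathbb E[M_n'W_n]=\sum_{j<n}\mathbb E\,\epsilon_j\psi(\rho_j)\psi(\rho_j').$$
The function $\psi^2$ is bounded and lies in $\mathcal L$. By Lemma 7, both $\sum_{j<n}\mathbb E\,\psi(\rho_j)^2$ and $\sum_{j<n}\mathbb E\,\psi(\rho'_j)^2$ equal $n\pi(\psi^2)+O(d)$. Hence
$$\sum_{j<n}\mathbb E\big(\psi(\rho_j)-\epsilon_j\psi(\rho_j')\big)^2=2\,\mathbb E[(M_n-M_n')W_n]+O(d).\tag{12}$$

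By (7) and the moment bound, $\mathbb E(\ell_n'-\ell_n)\ll d$. The positivity in (10) then gives $\mathbb E|M_n-M_n'|\ll d$. Also $|M_n-M'_n|\ll n$ always. By Azuma's inequality, $|W_n|\ll\sqrt{n\log n}$ outside an event of probability $n^{-3}$. So (12) is $O(d\sqrt{n\log n})$.

**A lower bound.** Condition on $\mathcal G_j$, and suppose $\tau>j$. With probability $1/2$ we have $\xi_j'=1$. Given this, $\rho_{j+1}$ is determined. In contrast, $\rho'_{j+1}$ equals $2p$ or $2\tilde p$ with probabilities $\tilde p$ and $p$, where $p=p(\rho_j')$. Therefore
$$\mathbb E\big[(|\psi(\rho_{j+1})|-|\psi(\rho'_{j+1})|)^2\mid\mathcal G_j\big]\ge f_0(\rho_j')\,1_{\tau>j}.$$
Using (12) with $n+1$ in place of $n$, we obtain
$$\mathbb E\sum_{j<\tau\wedge n}f_0(\rho_j')\ll d\sqrt{n\log n}.$$
By optional stopping with the function $g_{f_0}$, the left side equals
$$\pi(f_0)\,\mathbb E(\tau\wedge n)+O\Big(1+\mathbb E\max_{j\le n}|\log\rho_j'|\Big).$$
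The error is $O(d+\log n)$ by the moment bound. This proves (11).

**Conclusion.** Take $d=(\log N)^{1/8}$ and $n=\lfloor(\log N)^{1/3}\rfloor$. The bound (11) tends to zero. During the first $2n$ ticks all rows are $N^{o(1)}$, so (5) transfers this to integer pairs. Thus whp $T^nw=T^nw'$, and a subtraction occurs within the next $n$ ticks.

A descendant $z$ as in the statement has a row of size at most $e^d$. It therefore lies between $w$ and $w'$, and Lemma 11 gives $T^nz=T^nw$ up to order. Both $C(z)$ and $C(w)$ then equal $C(T^nw)+O(n)$. ∎

Corollary 9, Proposition 10 and Lemma 6 together give
$$\frac{C(w)-\mu\log Q}{\sqrt{\log Q}}\Rightarrow\mathcal N(0,\sigma^2)\quad\text{under the Farey law on }\mathcal F_Q.\tag{13}$$

## 7. Proof of Theorem 1

First let $u$ be uniform among the $\varphi(q)/2$ odd units in $(0,q)$. After the first tick we are at the site
$$r^{(0)}=(2,1),\qquad w^{(0)}=((q-u)/2,\,u).$$
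Further ticks give sites $(r^{(j)},w^{(j)})$. By (2), their residues are
$$a_j\equiv\pm2^{-j-1}u\pmod q.\tag{14}$$
For each $j$ the map $u\mapsto a_j$ is injective, and there are at most $3L$ ticks. By Lemma 5, whp every $a_j$ is balanced. In that case every step costs $O(\log L)$.

**Step 1: the first half.** Let $\mathcal S$ be a family of strings, none a prefix of another, whose final rows satisfy $r_1r_2\le qe^{-h'}$, where $h'\ge h/3$. Their model probabilities $2/(r_1r_2)$ sum to at most 1, so $\#\mathcal S\le qe^{-h'}$. For a function $x$ on $\mathcal S$ with $|x|\le1$, define
$$F(a)=\sum_{\mathbf s\in\mathcal S}x(\mathbf s)\,1[a/q\in J_{r(\mathbf s)}].$$
We regard $x$ as a random variable, equal to zero if no string of $\mathcal S$ occurs.

The inputs beginning with $\mathbf s$ correspond bijectively to the units in $qJ_{r(\mathbf s)}$. This correspondence and (14) also hold without coprimality. So $a$ and the length of $\mathbf s$ determine $u$, and hence $\mathbf s$. It follows that
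$$|F|\le2L,\qquad\operatorname{TV}(F)\le2qe^{-h'},\qquad2\langle F\rangle=\mathbb E_{\rm model}\,x+O(e^{-h'}).\tag{15}$$
Proposition 4 with $G=1$ gives
$$\mathbb E_u\,x=\mathbb E_{\rm model}\,x+o(1).\tag{16}$$

Let $K$ be the first tick with $\ell_K\ge L-h$, and put $m_1=\lfloor h/(2\lambda)\rfloor$. By Proposition 8 and (7), in the model whp
$$\ell_K\le L-h+\sqrt h,\qquad\ell_{K+m_1}=\ell_K+\lambda m_1+o(h)\le L-h/3.\tag{17}$$
By (16), the same holds whp for the actual run.

**Step 2: crossing the middle.** Put $\delta=\delta_0/(8\lambda)$, and choose an even integer $m$ with
$$m\log2=(2-2\delta)h+O(1).$$
Whp $|r^{(K)}|\le q^{1/2}$. The rows then remain below $q^{1/2}e^{2h}$ for the next $m$ ticks, so the algorithm does not terminate during them.

Every tick increases $\ell$ by at least $\log2$. By (17), the first $m_1$ of these ticks add a further $\delta_0m_1+o(h)=4\delta h+o(h)$. So whp $\ell_{K+m}\ge L+h+\delta h$. Using $r\cdot w=q$ and balancedness, we get
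$$Qe^{-3h}\le\min_iw_i^{(K+m)}\le|w^{(K+m)}|\le Q.\tag{18}$$
By (14) and (18), $w^{(K+m)}$ is, up to order, a descendant of
$$\hat w:=w^*(2^{-m}a_K)\in\mathcal F_Q.$$

**Step 3: independence.** Let $\mathcal S$ now consist of the strings stopped at $K$ with $\ell_K\le L-h+\sqrt h$, and define $F$ as in Step 1. Let $y$ be a function on $\mathcal F_Q$ with $|y|\le1$. Put $G(b)=y(w)$ when $-b/q\in J_w$ modulo 1, and $G=0$ at endpoints. Then $\operatorname{TV}(G)\ll qe^{-h}$. By (4),
$$\mathbb E_u[x\,y(\hat w)]=\frac2{\varphi(q)}\sum_{(a,q)=1}F(a)G(2^m\bar a)=\frac2{\varphi(q)}\sum_{(a,q)=1}F(2^{m/2}a)\,G(2^{m/2}\bar a).$$

Dilation by $2^{m/2}$ preserves means, and multiplies total variation by at most $2^{m/2}\ll e^{(1-\delta)h}$. Both dilated functions therefore have total variation at most $qe^{-\delta h/2}$. Proposition 4 applies, with normalised error $O(Le^{-\kappa\delta h/2}\log L)=o(1)$. Together with (15), it gives
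$$\mathbb E_u[x\,y(\hat w)]=\mathbb E_{\rm model}[x]\;\mathbb E_{\rm Farey}[y]+o(1),\tag{19}$$
uniformly in $x$ and $y$.

**Step 4: the limit law.** By (19), whp $\hat w$ avoids the exceptional set of Proposition 10 with $N=Q$. Since $3h\le(\log Q)^{1/9}$ for large $q$, (18) gives
$$C(w^{(K+m)})=C(\hat w)+O(L^{1/3}).$$
Let $X$ be the cost of the steps completed by time $K$. The steps crossing the middle cost $O(h)$. So whp
$$C(u,q)=X+C(\hat w)+O(L^{1/3}).$$

Apply (19) to characteristic functions, using Proposition 8 with $t=(L-h)/2$ and using (13). The two summands are asymptotically independent Gaussians, each with mean $\mu t$ and variance $\sigma^2t$. Hence
$$\big(C(u,q)-\mu L\big)/\sqrt L\Rightarrow\mathcal N(0,\sigma^2).$$
Since $C\ll L$ always, we also get $\mathbb E\,C\sim\mu L$. Averaging over $q$ and comparing with [Mo, Theorem 2] identifies $\mu$ with $\mu(c)$.

**Step 5: removing the restrictions on $u$.** Proposition 8 allows any initial row. The limit law therefore holds conditionally on any fixed initial string.

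A string of $n$ ticks confines $u/q$ to an interval of length $2^{n+1}e^{-\ell_n}$. This length tends to zero in model probability, because $\lambda>\log2$. Also $u/q$ is asymptotically uniform. Thus, for fixed $j$, the event $u<2^{-j}q$ can be approximated in probability by finite unions of initial strings. The limit law consequently holds conditionally on this event.

Now let $u$ be a uniform unit of either parity. The event $2^j\,\|\,u$ has limiting probability $2^{-j-1}$. Given this event, the odd part of $u$ is a uniform odd unit below $2^{-j}q$. This removes the parity condition.

Finally drop coprimality, and put $d=\gcd(u,q)$. Given $d$, the number $u/d$ is a uniform unit, or a uniform odd unit, modulo $q/d$. Moreover $C(u,q)=C(u/d,q/d)$ and
$$\mathbb E\log d\ll\sum_{p^k\mid q}\frac{\log p}{p^k}\ll\log L=o(\sqrt L),$$
where the sum is over prime powers. So the limit law is unchanged. In every case, the asymptotic for the mean follows from $C\ll L$. ∎
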